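\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title[Models and short curves for Heegaard splittings]{Uniform models and short curves for Heegaard splittings of distance at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a model for the hyperbolic metric of every Heegaard splitting of Hempel distance at least $3$. The model is glued from maximally cusped I-bundles and from blocks in a finite list. It is almost isometric to the hyperbolic manifold outside a region whose size is bounded in terms of the genus, and it computes the volume up to a bounded additive error. No randomness and no bound on the injectivity radius is assumed.

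As an application we settle a conjecture of Feller, Sisto and Viaggi on short curves. A large subsurface projection of the disk sets always makes the boundary of the subsurface short. The converse is false, but a corrected form of it holds for all except boundedly many geodesics.
\end{abstract}

\maketitle

\section{Introduction}

A Heegaard splitting $M=H^-\cup_\Sigma H^+$ of genus $g\ge2$ is encoded by its two \emph{disk sets} $\D^\pm$. These are the sets of vertices of the curve graph $\mc C$ of $\Sigma$ that bound disks in $H^\pm$. If the \emph{Hempel distance} $d_{\mc C}(\D^-,\D^+)$ is at least $3$, then $M$ is hyperbolic by work of Hempel \cite{Hem01} and Perelman. One would like to read its metric off the disk sets.

Feller, Sisto and Viaggi \cite{FSV19} proved two theorems in this direction. The first gives a $K$-bilipschitz model, with $K$ close to $1$, for \emph{random} splittings. The second shows that a curve on $\Sigma$ is short if its complement carries a large projection of the disk sets, provided that the curve is non-separating and \emph{pared acylindrical} in both handlebodies.

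In this article we prove theorems of both kinds for all splittings of distance at least $3$, and for all curves.

\subsection*{Uniform models}
Two pants decompositions $P,R$ of a closed surface $S$ determine a maximally cusped structure on $S\times[0,1]$. We denote its convex core by $Q(P,R)$. Its geometry is known through the work of Minsky \cite{Min10} and Brock, Canary and Minsky \cite{BCM12}. The inside of a handlebody can contain long product regions of smaller genus, so our model uses several such pieces.

\begin{dfn}[Descent and Scheme]
A \emph{descent} of a handlebody $V$ of genus at least $2$ consists of
\begin{itemize}
\item a pants decomposition $R_V$ of $\partial V$,
\item a curve $\delta_V\in R_V$ that bounds a disk in $V$, and
\item a descent of each component $V'$ of genus at least $2$ of $V$ cut along that disk.
\end{itemize}
The curves of $R_V-\delta_V$ induce a pants decomposition $P_{V'}$ of $\partial V'$, after we discard inessential curves and repetitions.

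A \emph{scheme} $\sigma$ is a descent of $H^-$ together with a descent of $H^+$. Its \emph{levels} are the pair $(R_{H^-},R_{H^+})$ and the pairs $(P_{V'},R_{V'})$ for all the smaller handlebodies $V'$ that occur. We set
\[
v(\sigma):=\sum_{(P,R)\text{ level of }\sigma}\vol Q(P,R).
\]
We call $\sigma$ \emph{efficient} if $v(\sigma)\le\inf_{\sigma'}v(\sigma')+1$.
\end{dfn}

These notions depend only on the disk sets and make no reference to the metric of $M$.

\begin{mainthm}\label{volume}
There is $C=C(g)$ such that every genus $g$ splitting $M$ of Hempel distance at least $3$ satisfies
\[
\bigl|\vol(M)-\inf_\sigma v(\sigma)\bigr|\le C.
\]
\end{mainthm}

A scheme has $2g-3$ levels. We glue the corresponding pieces $Q(P,R)$ to $2g-2$ blocks, one for each compression, taken from a finite list that depends only on $g$. The result is a finite volume hyperbolic manifold $\mb M_\sigma$, which is the complement of a link in $M$ (see Section~\ref{sec:model}). We write $\mc N_r$ for the open $r$-neighborhood.

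\begin{mainthm}\label{model}
For all $K>1$ and $r\ge1$ there is $C=C(g,K,r)$ with the following property. Let $M$ be a genus $g$ splitting of Hempel distance at least $3$ and let $\sigma$ be any efficient scheme. Then there are closed sets $E\subset\mb M_\sigma$ and $E'\subset M$ with
\[
\vol\mc N_r(E)\le C,\qquad\vol\mc N_r(E')\le C,
\]
and a $K$-bilipschitz diffeomorphism $\mb M_\sigma-E\to M-E'$ that is homotopic in $M$ to the inclusion.
\end{mainthm}

In particular, the thick parts of $E$ and $E'$ are covered by boundedly many unit balls.

In the model of \cite[Theorem 5]{FSV19}, the product piece accounts for the random walk between the times $\ep n$ and $(1-\ep)n$, and the geometry inside the two handlebody pieces is not described. Theorem~\ref{model} describes the handlebodies as well, up to a bounded region. The models of Brock, Minsky, Namazi and Souto \cite{BMNS16} require bounded combinatorics, and the structure theorem of Biringer and Souto \cite{BS} for manifolds of bounded rank requires a lower bound on the injectivity radius. Hamenst\"adt and J\"ackel \cite{HJ22} approximate $M$ by a gluing of two hyperbolic handlebodies when a geodesic between the disk sets has a long segment of bounded combinatorics. They also bound $\vol(M)$ from below by a multiple of the Hempel distance.

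By Brock \cite{Bro03}, $\vol Q(P,R)$ is comparable to the distance from $P$ to $R$ in the pants graph. Thus Theorem~\ref{volume} is an additive counterpart of the multiplicative estimate in terms of pants distance announced by Brock and Souto (see \cite[Section 8]{Sou07}).

The proof has two parts. First we use sweepouts of bounded area to find, one level at a time, pants decompositions whose removal increases the volume by a bounded amount. These curves need not be short, so the Drilling Theorem \cite{BB04} does not apply. We replace it with Theorem~\ref{filling}: a Dehn filling that loses a bounded amount of volume is almost isometric outside a bounded region, however large the manifold is. This comes from the natural maps of Besson, Courtois and Gallot \cite{BCG95}.

\subsection*{Short curves}
For a proper essential subsurface $W\subset\Sigma$, possibly an annulus, let $d_W(\D^-,\D^+)$ be the smallest distance between the projections to $W$ of a curve in $\D^-$ and a curve in $\D^+$. It is conjectured in \cite{FSV19}, and again in \cite{FSV24}, that in a sufficiently complicated splitting a curve is short if and only if it lies on the boundary of some $W$ with $d_W(\D^-,\D^+)$ large. We prove one implication and disprove the other.

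\begin{mainthm}\label{short}
There is $C=C(g)$ with the following property. Let $M$ be a genus $g$ splitting of Hempel distance at least $3$ and let $W\subset\Sigma$ be a proper essential subsurface with $d_W(\D^-,\D^+)\ge C$. Then every component $\gamma$ of $\partial W$ satisfies
\[
0<\ell_M(\gamma)\le C/d_W(\D^-,\D^+).
\]
\end{mainthm}

For pared acylindrical $\gamma$ such a bound is proved in \cite[Theorem 6]{FSV19} when $W=\Sigma-\gamma$, and in \cite{FSV24} for general $W$. The two-sided formula of \cite{FSV24} also shows that the order $1/d_W$ cannot be improved in general. A qualitative version for $\partial W$ far from both disk sets is in \cite{HJ22}. In Theorem~\ref{short} the curve $\gamma$ may be disjoint from essential annuli and disks, and $W$ may be compressible.

\begin{mainthm}\label{counter}
For all $g\ge2$ and $D\ge3$ there are splittings $M_n=H_n^-\cup_\Sigma H^+$ of genus $g$ and Hempel distance at least $D$, and a curve $\gamma\subset\Sigma$, such that $\gamma$ is isotopic to a geodesic in $M_n$ and
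\[
\ell_{M_n}(\gamma)\to0,\qquad\sup_n\sup_Wd_W(\D_n^-,\D^+)<\infty.
\]
\end{mainthm}

The converse becomes almost true if we use the levels of a scheme in place of the disk sets. Below, $d_\gamma$ is the annular coefficient, and $S_\gamma$ is $1$ plus the sum of the large coefficients of the non-annular subsurfaces that have $\gamma$ in their boundary.

\begin{mainthm}\label{converse}
There are $\ep_g>0$ and $C=C(g)$ with the following property. Let $M$ be a genus $g$ splitting of Hempel distance at least $3$ and let $\sigma$ be an efficient scheme. With at most $C$ exceptions, each primitive closed geodesic of $M$ shorter than $\ep_g$ is homotopic to a simple closed curve $\gamma$ on the surface of a level $(P,R)$ such that
\begin{equation}\label{formula}
\ell_M(\gamma)\asymp\frac{S_\gamma(P,R)}{S_\gamma(P,R)^2+d_\gamma(P,R)^2}.
\end{equation}
Conversely, with at most $C$ exceptions, the curves with $S_\gamma(P,R)+d_\gamma(P,R)\ge C$ represent pairwise distinct primitive geodesics of $M$ and satisfy \eqref{formula}.
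\end{mainthm}

\subsection*{On the scope}
We do not describe the metric on the bounded region $E'$, and we do not compute the lengths of the exceptional geodesics in Theorem~\ref{converse}. Splittings of distance at most $2$ are not treated. Unlike \cite{FSV19,FSV24,HJ22}, we use Perelman's work, so we obtain no new proof of hyperbolization.

\subsection*{Overview}
Section~\ref{sec:prelim} collects the tools. Part~1 (Sections~\ref{sec:filling}--\ref{sec:model}) proves the filling theorem, finds the pants decompositions, and deduces Theorems~\ref{volume} and~\ref{model}. Part~2 proves Theorem~\ref{short} in Section~\ref{sec:short} and Theorems~\ref{counter} and~\ref{converse} in Section~\ref{sec:converse}.

\section{Preliminaries}\label{sec:prelim}

All manifolds are orientable. The letter $C$, the word \emph{bounded} and the symbol $\asymp$ refer to constants that depend only on $g$, and $C$ may change from line to line. A diffeomorphism is \emph{$K$-bilipschitz} if its derivative distorts lengths by a factor of at most $K$.

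Subsurfaces are connected, essential and not pairs of pants. For multicurves $A,B$ that cut $W$ we set $d_W(A,B)={\rm diam}(\pi_W(A)\cup\pi_W(B))$. The distance in the pants graph is $d_{\mc P}$. On the boundary of a handlebody, a \emph{disk curve} is an element of the disk set. A curve is \emph{disk-busting} if it crosses every disk curve, and a pants decomposition is \emph{disk-free} if it contains no disk curve.

\subsection{Volumes of pairs}
A \emph{pair} $(Y,P)$ consists of a compact $3$-manifold $Y$ with no boundary spheres and a pants decomposition $P$ of the components of $\partial Y$ that are not tori. Let $D(Y,P)$ be the double of $Y$ along the pairs of pants. Its boundary consists of tori. We set
\[
v(Y,P):=\tfrac12v_3\,\|D(Y,P)\|,
\]
where $\|\cdot\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. If $P$ is empty, this is $v(Y)=v_3\|Y\|$.

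The pair is \emph{incompressible} if $Y$ is irreducible and its boundary pants and tori are incompressible. For example, a handlebody with a disk-free pants decomposition is incompressible. The pair is \emph{hyperbolic} if the complement in $Y$ of $P$ and the tori has a finite volume hyperbolic metric with totally geodesic boundary. To \emph{glue} two pairs, we identify two boundary components so that their pants decompositions match, and we drill out those curves.

\begin{lem}\label{pairs}
The following hold.
\begin{enumerate}[\rm(1)]
\item The volume of a hyperbolic pair is $v(Y,P)$. The invariant $v$ is additive under connected sum and does not increase under Dehn filling.
\item Gluing incompressible pairs gives an incompressible pair, and $v$ is additive under such gluings.
\item If $(Y,P)$ is incompressible and its boundary components have genus at most $g$, then $v(Y,P')\le v(Y,P)+Cd_{\mc P}(P,P')$ for every $P'$.
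\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is standard, as is additivity along incompressible tori \cite{Gro82,Som81,Thu}.

In (2), incompressibility follows from an innermost disk argument. After doubling, it is enough to show the following: if $N$ is irreducible with incompressible toral boundary, then cutting $N$ along disjoint incompressible pairs of pants does not change $v$. Put the pants in minimal position with respect to the JSJ tori. Each curve of intersection is peripheral in its pair of pants. So the pants are cut into smaller pants and essential annuli, and the annuli lie in Seifert pieces. In a hyperbolic piece the pants are isotopic to totally geodesic ones \cite{Ada85}, so cutting and doubling gives twice the volume. In a Seifert piece the surfaces are horizontal or vertical, so cutting and doubling gives Seifert manifolds. Now use additivity along tori.

For (3), there are finitely many types of pairs $(S\times[0,1],P_0\times\{0\}\cup P_1\times\{1\})$ with $d_{\mc P}(P_0,P_1)=1$, and they are incompressible. Glue $d_{\mc P}(P,P')$ of them to $(Y,P)$. Then $(Y,P')$ is a Dehn filling of the result.
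\end{proof}

We write $v(P,R)$ for $v(S\times[0,1],P\times\{0\}\cup R\times\{1\})$. The lemma gives
\begin{equation}\label{triangle}
v(P,R)\le v(P,P')+v(P',R),\qquad v(P,R)\le Cd_{\mc P}(P,R).
\end{equation}

By Perelman's work, a closed Riemannian $3$-manifold $Y$ with $\scal\ge-6$ has volume at least $v(Y)$; see \cite[Section 93]{KL08} and \cite{AST07}. Consequently every metric on a closed $3$-manifold $Y$ satisfies
\begin{equation}\label{perelman}
v(Y)\le\int_Y(\scal_-/6)^{3/2},
\end{equation}
where $\scal_-$ is the negative part of the scalar curvature. Indeed, if $v(Y)>0$, then $Y$ has no metric with $\scal\ge0$, so some conformal factor $u^4$ gives scalar curvature $-6$. Multiplying $-8\Delta u+\scal\cdot u=-6u^5$ by $u$ and integrating gives $6\int u^6\le\int\scal_-u^2$. H\"older's inequality then gives \eqref{perelman}.

\subsection{Maximally cusped structures}
An essential annulus in a handlebody $V$ can be boundary compressed to an essential disk disjoint from it. So if all curves of $P$ are disk-busting, then $(V,P)$ is pared acylindrical, and it is hyperbolic by Thurston's Hyperbolization Theorem.

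The same theorem produces $Q(P,R)$ when $P$ and $R$ have no common curve. In general we let $Q(P,R)$ be the union of the maximally cusped convex cores $Z\times[0,1]$, over the components $Z$ of $S-(P\cap R)$ that are not pants. Its boundary consists of totally geodesic thrice-punctured spheres, and its volume is $v(P,R)$.

For a curve $\gamma\notin P\cup R$ put
\[
S_\gamma(P,R):=1+\sum\bigl\{d_Y(P,R):\ Y\text{ non-annular},\ \gamma\subset\partial Y,\ d_Y(P,R)>K_0\bigr\}.
\]
The next statement is the Length Bound Theorem of \cite{BCM12} together with \cite[Section 9]{Min10}, applied to each component of $Q(P,R)$.

\begin{thm}\label{lbt}
There are $K_0$, $\ep_1$ and $C$, depending only on $g$, such that the following holds for surfaces $S$ of genus at most $g$. Every primitive closed geodesic in $Q(P,R)$ shorter than $\ep_1$ is homotopic to a simple closed curve on $S$. Let $\gamma\notin P\cup R$ be such a curve, or a curve with $S_\gamma+d_\gamma\ge C$. Then its complex length $\lambda=\ell+i\theta$, with $|\theta|\le\pi$, satisfies
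\[
\ell\asymp\frac{S_\gamma}{S_\gamma^2+d_\gamma^2},\qquad\frac{\ell}{|\lambda|^2}\asymp S_\gamma.
\]
\end{thm}

\subsection{Perturbing pants decompositions}

\begin{lem}\label{nontrivial}
Let $\mc A$ be a possibly empty multicurve on a closed surface $S$ of genus at least $2$. There is a finite set of pants decompositions containing $\mc A$ with the following property. If $\rho$ is a nontrivial homomorphism from $\pi_1S$ to a torsion-free group and $\rho$ kills no curve of $\mc A$, then one of these decompositions has no curve killed by $\rho$.
\end{lem}

\begin{proof}
The kernels of such $\rho$ form a closed subset of $\{0,1\}^{\pi_1S}$. Containing no curve of a given decomposition is an open condition. By compactness it is enough to find one decomposition for each $\rho$.

Choose $P\supset\mc A$ with the largest possible number of surviving curves. This number is positive, because simple curves generate $\pi_1S$. Suppose that some curve of $P$ is killed. Then some pair of pants has a killed boundary curve $\alpha$ and a surviving one $\beta$. Let $Z$ be the component of $S-(P-\alpha)$ that contains $\alpha$.

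If $Z$ is a one-holed torus, then $\beta$ is a commutator with $\alpha$ and is killed, which is absurd. So $Z$ is a four-holed sphere, and $\pi_1Z$ is generated by boundary loops $a,b,c$ such that $ab$, $bc$ and $ac$ are simple. If these three curves were killed, then $\rho(a)^2=1$ and $\rho$ would be trivial on $\pi_1Z$. So one of them survives and can replace $\alpha$. This contradicts the choice of $P$.
\end{proof}

\begin{lem}\label{generic}
Let $V$ be a handlebody of genus between $2$ and $g$. Every pants decomposition $P$ of $\partial V$ is at bounded pants distance from one whose curves are all disk-busting.
\end{lem}

\begin{proof}
There are finitely many types of $P$ up to homeomorphism of the surface. So by Lemma~\ref{nontrivial} we may assume that $P$ is disk-free. For the same reason we can choose $R$ at bounded pants distance from $P$ such that each curve of $R$ has distance at least $3$ in $\mc C$ from each curve of $P$. Let $T$ be the product of the Dehn twists about $P$. Then $d_{\mc P}(P,T^kR)=d_{\mc P}(P,R)$.

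Let $\beta$ be a curve that does not cross some component of $R$. Then $\beta$ crosses every curve of $P$, and its twisting about these curves is within a bounded amount of that of $R$. Hence $T^k\beta$ is a cyclic concatenation of essential arcs in the pants, alternating with powers $\alpha^{\pm k+O(1)}$ of curves $\alpha\in P$. The arcs belong to a finite list, and neither the list nor the error depends on $\beta$ or $k$.

The pants are $\pi_1$-injective in $V$, so consecutive powers do not commute in $\pi_1V$. Their axes in the Cayley tree therefore have distance and overlap bounded independently of $\beta$ and $k$. For large $k$ it follows that no curve $T^k\beta$ is trivial in $\pi_1V$. So the curves of $T^kR$ are disk-busting.
\end{proof}

\part{Model manifolds}

\section{Fillings with bounded loss of volume}\label{sec:filling}

In this section we prove our substitute for the Drilling Theorem. It makes no assumption on the filling slopes.

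\begin{thm}\label{filling}
For all $K\in(1,2]$ and $r\ge1$ there is $c=c(K,r)$ with the following property. Let $M$ be a closed hyperbolic $3$-manifold and let $L\subset M$ be a nonempty link with hyperbolic complement $X$. Put $\Delta=\vol X-\vol M>0$. Then there are closed sets $E\subset X$ and $E'\subset M$ with
\[
\vol\mc N_r(E)\le c\Delta,\qquad\vol\mc N_r(E')\le c\Delta,
\]
and a $K$-bilipschitz diffeomorphism $F:X-E\to M-E'$ that is homotopic in $M$ to the inclusion.
\end{thm}

\subsection{The natural map}
Let $\nu_x$ be the visual probability measure on $\partial\mb H^3$ seen from $x$. Let $\phi:\partial\mb H^3\to\partial\mb H^3$ be a measurable map such that $\phi_*\nu_x$ has no atoms. Define $F(x)$ to be the barycenter of $\phi_*\nu_x$, which is the unique minimum of the averaged Busemann function. The map $F$ is smooth by the implicit function theorem. The next lemma is the Jacobian estimate of \cite{BCG95}, with a version of their analysis of near equality.

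\begin{lem}\label{natural}
We have $|\Jac F|\le1$. For all $\eta,s>0$ there is $\delta>0$, independent of $\phi$, such that if $\Jac F(x)>1-\delta$, then on $B(x,s)$ the map $F$ is $\eta$-close to an isometry in the $C^1$ sense.
\end{lem}

\begin{proof}
Normalize so that $x=F(x)=0$ in the ball model, and write $\nu=\nu_0$. Put
\[
\mathsf H=\int\phi(\xi)\phi(\xi)^T\,d\nu,\qquad\mathsf A=\int\phi(\xi)\,\xi^T\,d\nu.
\]
Differentiating the barycenter equation gives $(I-\mathsf H)\,dF=2\mathsf A$. The matrix $I-\mathsf H$ is invertible because there are no atoms. Since $\int\xi\xi^Td\nu=I/3$, we have
\begin{equation}\label{variance}
\mathsf H-3\mathsf A\mathsf A^T=\int(\phi-3\mathsf A\xi)(\phi-3\mathsf A\xi)^T\,d\nu\ge0.
\end{equation}
Let $u=\sqrt{27\det\mathsf H}$. Then $u\le1$ because $\mathsf H$ has trace $1$, and $27|\det\mathsf A|\le u$ by \eqref{variance}. If $u=0$, the Jacobian vanishes. Otherwise let $e_2,e_3$ be the elementary symmetric functions of the eigenvalues of $\mathsf H$. From $e_2^2\ge3e_3$ we get $\det(I-\mathsf H)=e_2-e_3\ge u(9-u)/27$. Therefore
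\[
|\Jac F(x)|\le\frac8{9-u}\cdot\frac{27|\det\mathsf A|}{u}\le1.
\]

Now take a sequence of maps $\phi$ for which the Jacobian at $0$ tends to $1$. Both factors above tend to $1$. Hence $\mathsf H\to I/3$, and then $3\mathsf A\mathsf A^T\to I/3$ by \eqref{variance}. Along a subsequence $3\mathsf A$ converges to a rotation. Taking the trace in \eqref{variance} shows that $\phi$ converges to this rotation in $L^2(\nu)$. The densities $d\nu_y/d\nu$ are uniformly bounded for $y$ in a compact set. So the barycenters $F(y)$, and the integrals that determine $dF_y$, converge locally uniformly to those of the rotation.
\end{proof}

\subsection{The proof of Theorem~\ref{filling}}
Choose a compact submanifold $X_0\subset X$ with $\vol(X-X_0)\le\Delta$. Let $O$ be the orbifold with underlying space $M$ and cone angle $2\pi/k$ along $L$. By Thurston's Hyperbolic Dehn Surgery Theorem, for large $k$ it is a hyperbolic orbifold $\mb H^3/\Gamma$ with $\vol O\le\vol X$. Moreover, $\mc N_{20r}(X_0)$ embeds in the smooth part of $O$ by a map homotopic to the inclusion, with bilipschitz constant tending to $1$. We take $k$ so large that this constant is less than $\sqrt K$ and that the embedding changes the volume of any set by at most $\Delta$.

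Killing the meridians gives a surjection $\Gamma\to\pi_1M$. It admits a measurable equivariant boundary map $\phi$ \cite{BM96}, which cannot be essentially constant. The action of $\Gamma$ on pairs of boundary points is ergodic, so the set $\{\phi(\xi)=\phi(\xi')\}$ is null and $\phi_*\nu_x$ has no atoms. The natural map descends to $F:O\to M$. It induces the identity on $\pi_1M$, so it is homotopic to the identity and has degree $1$. Thus
\[
\int_O(1-\Jac F)=\vol O-\vol M\le\Delta.
\]

By Lemma~\ref{natural} we can fix $\delta=\delta(K,r)<1$ such that, wherever $\Jac F(x)>1-\delta$, the lift of $F$ is a $\sqrt K$-bilipschitz embedding of the ball of radius $12r$ about a lift of $x$. Put
\[
B=\{\Jac F\le1-\delta\}\cup(O-{\rm int}\,X_0),\qquad M_0=M-F(B),\qquad G=F^{-1}(M_0).
\]
Then $\vol(M-M_0)\le\vol B\le(2+1/\delta)\Delta$. Every preimage of a point of $M_0$ has positive Jacobian, so such a point has exactly one preimage. Also $G\subset X_0$, and the volume of $G$ in $O$ is at least $\vol M_0$. Hence $\vol(X-G)\le(4+1/\delta)\Delta$.

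From now on we use the metric of $X$. The map $F$ is a $K$-bilipschitz local diffeomorphism on $\mc N_{7r}(G)$.

{\bf Claim.} $F$ is injective on $\mc N_{2r}(G)$.

Suppose that $F(x)=F(x')$ for two points of this set. Join $x$ to some $z\in G$ by a path shorter than $2r$. Its image is shorter than $4r$, so it lifts to a path in $\mc N_{7r}(G)$ starting at $x'$. This lift ends at a preimage of $F(z)\in M_0$, hence at $z$. Uniqueness of lifts gives $x=x'$.

Set $E=X-\mc N_{2r}(G)$ and $E'=M-F(\mc N_{2r}(G))$. Then $\mc N_r(E)\subset X-G$. By path lifting, $F(\mc N_{2r}(G))$ contains $\mc N_r(M_0)$, so $\mc N_r(E')\subset M-M_0$. This proves the theorem.\qed

\medskip
We record a consequence for later use. If $d(x,E)\ge1$, then $F(B(x,1))$ contains $B(F(x),1/2)$. A null-homotopic loop of length $l$ contracts within distance $l/2$ of its base point. Therefore
\begin{equation}\label{loops}
\text{$F$ and $F^{-1}$ keep essential loops of length $<1/2$ at $x$ and $F(x)$ essential.}
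\end{equation}

\section{Pants decompositions from sweepouts}\label{sec:sweep}

We now look for pants decompositions that can be drilled at bounded cost. They lie on surfaces of bounded area that have no compressions at small scale.

\subsection{Locally injective surfaces}
Let $N$ be a finite volume hyperbolic $3$-manifold. We fix a universal $\ep<1/100$ such that the components of $\{\inj<100\ep\}$ are tubes and cusps. We also require that a totally geodesic thrice-punctured sphere meets $\{\inj<4\ep\}$ only in its own cusps, and only within cusps of $N$. This holds for small $\ep$ by the Margulis Lemma.

\begin{dfn}[Locally Injective]
A \emph{small set} is a component of $\{\inj<\ep\}$, or a ball $B(x,\ep)$ with $\inj(x)\ge\ep$. An embedded surface $S\subset N$ is \emph{locally injective} if every loop in $S$ that lies in a small set and is null-homotopic in $N$ is null-homotopic in $S$.
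\end{dfn}

Small sets are open and $\pi_1$-injective, and every connected set of diameter less than $\ep$ lies in one. Since $\inj$ is $1$-Lipschitz, we also have the following.
\begin{itemize}
\item[$(*)$] If $U$ is small, then the union of $\mc N_\ep(U)$ and all the small sets that meet it lies in an embedded ball, a tube or a cusp. In particular its image in $\pi_1N$ is abelian.
\end{itemize}

\begin{pro}\label{cheap}
Let $S\subset N$ be a closed, connected, embedded, locally injective surface of genus between $2$ and $g$ and of bounded area. Suppose that $\pi_1S\to\pi_1N$ is nontrivial. Then $S$ has a pants decomposition $P$ whose curves are homotopically nontrivial in $N$ and which satisfies
\[
v(N-P)\le\vol N+C.
\]
Suppose also that some essential simple curve $\delta\subset S$ is null-homotopic in $N$ and lies in the $\ep$-neighborhood of a small set. Then $P$ is at bounded pants distance from a decomposition that contains a curve null-homotopic in $N$.
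\end{pro}

\begin{proof}
{\bf Step 1: a bounded graph.} By Breslin \cite{Bre09}, $N$ has a geodesic triangulation in which the tetrahedra meeting $\{\inj\ge\ep/2\}$ have diameter less than $\ep/10$ and belong to a fixed compact set of nondegenerate shapes. Move each vertex in $\{\inj\ge2\ep/3\}$ independently and uniformly at random within a ball of small universal radius. The shapes stay in a fixed compact set.

Let $\mc T$ be the union of the tetrahedra that now meet $\{\inj\ge\ep\}$. The line spanned by an edge of $\mc T$ has bounded density with respect to the invariant measure on lines. By Crofton's formula, the expected number of its intersections with $S$ is at most a constant times the area of $S$ near the edge. So we can choose the perturbation such that $S$ is transverse to $\mc T$ and meets its $1$-skeleton in boundedly many points. Each tetrahedron of $\mc T$ lies in a small set, and so does the closure of each component of $N-\mc T$.

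The intersection of $S$ with the $2$-skeleton of $\mc T$ consists of a graph of bounded size and of circles in the interiors of triangles. By local injectivity the circles bound disks in $S$. Let $\Theta$ be the union of these disks, and let $G$ be the part of the graph outside $\Theta$. There are finitely many possibilities for $(S,G)$ up to homeomorphism.

{\bf Step 2: the choice of $P$.} Call a component $\Phi$ of $S-G$ a \emph{face}. The set $\Phi-\Theta$ is connected, carries $\pi_1\Phi$, and lies in a small set. By local injectivity, the image of $\pi_1\Phi$ in $\pi_1S$ injects into an abelian subgroup of $\pi_1N$. So after we fill in complementary disks, each face becomes a disk or an annulus whose core is nontrivial in $N$.

These cores form a multicurve $\mc A$, determined by $(S,G)$. Any multicurve that does not cross $\mc A$ can be isotoped into a regular neighborhood $\widehat G$ of $G$ in $S$. For each type of $(S,G)$, fix the finite list of Lemma~\ref{nontrivial} and draw its members in $\widehat G$. Choose $P$ from this list with all curves nontrivial in $N$.

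{\bf Step 3: the volume.} The surface $\widehat G$ consists of disks transverse to edges of $\mc T$ and bands transverse to triangles. Its isotopy class is determined by the pattern of the arcs of $G$ in the triangles. So the link $P$ lies in the interior of a subcomplex of bounded size, and there are finitely many possibilities for it up to simplicial isomorphism and isotopy.

The shapes of the tetrahedra range in a compact set. Hence, after an isotopy, the components of $P$ have disjoint smooth tubular neighborhoods $S^1\times D^2$ on which the hyperbolic metric belongs to a fixed $C^2$-compact set of metrics.

Remove a smaller solid torus from each neighborhood. Using a fixed cutoff function, change the metric to a fixed flat product metric near the new boundary. This affects a region of bounded volume and keeps the scalar curvature bounded. Truncate the cusps of $N$ in the same way, so far out that the total cost is at most $1$.

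The link exterior has incompressible boundary, because no component of $P$ lies in a ball. So its double has twice its simplicial volume. Applying \eqref{perelman} to the double gives $v(N-P)\le\vol N+C$.

{\bf Step 4: the null-homotopic curve.} Make $\delta$ transverse to $G$, and let $Z_0$ be the union of the closed faces that it meets. Since $\delta$ is essential, it meets $\Phi-\Theta$ for each such face $\Phi$. By $(*)$, the image of $\pi_1Z_0$ in $\pi_1N$ is abelian. Let $Z$ be a regular neighborhood of $Z_0$ with its complementary disks filled in. Given $(S,G)$, there are boundedly many possibilities for $Z$.

If $Z$ has positive genus, then the boundary of any one-holed torus in $Z$ is null-homotopic in $N$. If $Z$ is planar, then so is any simple curve that partitions the components of $\partial Z$ as $\delta$ does, since it is homologous to $\pm\delta$ in $Z$. In both cases we find an essential simple curve, null-homotopic in $N$, in a finite list that depends only on $(S,G)$. The decomposition $P$ also comes from such a list, and the last assertion follows.
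\end{proof}

\subsection{Sweepouts}
Let $Y$ be a closed manifold with a genus $h$ splitting, or a genus $h$ handlebody. Let $\Sigma_t$, for $t\in[0,1]$, be the standard family of level surfaces that runs from a spine to the other spine, or to $\partial Y$. A \emph{sweepout} is a family $S_t=\psi_t(\Sigma_t)$, where $\psi_t$ is a smooth family of diffeomorphisms isotopic to the identity.

\begin{thm}\label{minmax}
Suppose that $Y$ has sectional curvature at most $-1/2$ and that $\partial Y$ is empty or strictly mean convex. Then $Y$ has a sweepout by surfaces of area at most $\max\{8\pi h,\area\partial Y\}+1$.
\end{thm}

This is a known consequence of Simon--Smith min-max theory. If the infimum over sweepouts of the largest area exceeds $\area\partial Y$, then it equals $\sum n_i\area\Gamma_i$ for closed minimal surfaces $\Gamma_i$ in the interior. For the case with boundary see \cite[Theorem 2.1]{MN12} and \cite{KLS}. By \cite[Theorem 1.2 and the remark after it]{Ket19},
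\[
\sum_{\text{orientable}}n_i\,{\rm genus}(\Gamma_i)+\frac12\sum_{\text{non-orientable}}n_i\,({\rm genus}(\Gamma_i)-1)\le h,
\]
and Gauss--Bonnet gives $\area\Gamma_i\le4\pi|\chi(\Gamma_i)|$. Such sweepouts were applied to hyperbolic splittings in \cite{BCW04,Bre11}. The labelling in the next proof is in the spirit of Rubinstein and Scharlemann \cite{RS96}.

\begin{pro}\label{closed}
If $M$ has Hempel distance at least $3$, then there is a pants decomposition $P$ of $\Sigma$, disk-free in both handlebodies, with
\[
v(H^-,P)+v(H^+,P)\le\vol M+C.
\]
\end{pro}

\begin{proof}
Take a sweepout of bounded area. Let $I^\pm\subset(0,1)$ be the set of times at which $S_t$ has a disk curve for the $\pm$ side that lies in a small set. These sets are open. They are nonempty, because near a spine there are disk curves of tiny diameter.

They are also disjoint. Two disk curves for opposite sides fill $S_t$, so their union is connected and carries $\pi_1M$. By $(*)$ they cannot both lie in small sets. Hence there is $t\notin I^-\cup I^+$.

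Suppose that an essential loop of $S_t$ lies in a small set $U$ and is null-homotopic in $M$. Take a null-homotopy in $U$ transverse to $S_t$. Among the curves in the preimage of $S_t$ that are essential in $S_t$, take an innermost one. Capping off the inessential curves inside it shows that it is null-homotopic in one of the handlebodies. Apply the Loop Theorem to the component $Z$ of $S_t\cap U$ that contains this curve, and to the normal subgroup $\ker(\pi_1Z\to\pi_1S_t)$. We obtain a disk curve in $U$, contrary to the choice of $t$.

So $S_t$ is locally injective, and we conclude by Proposition~\ref{cheap} and Lemma~\ref{pairs}(2).
\end{proof}

The surfaces of a sweepout may intersect each other, so we cannot take further decompositions from the same sweepout. We start again in a hyperbolic handlebody.

\begin{pro}\label{handle}
Let $(V,P)$ be a hyperbolic pair, where $V$ is a handlebody of genus at most $g$. Then there is a disk-free decomposition $P_1$ with
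\[
v(P,P_1)+v(V,P_1)\le v(V,P)+C
\]
which is at bounded pants distance from a decomposition containing a disk curve.
\end{pro}

\begin{proof}
Let $N=D(V,P)$, with its hyperbolic metric. We first construct a sweepout of bounded area inside one half $V\subset N$.

Each cusp of $V$ has coordinates $x\in\mb R/b\mb Z$, $|y|\le a$ and $s\ge0$, with metric $ds^2+e^{-2s}(dx^2+dy^2)$. For large $T$, let $\chi(s)$ be a cutoff function that passes from $0$ to $1$ on $[T/2,T/2+1]$. Replace the cusp by the region $s\le T$ with the metric
\[
ds^2+f_+^2dx^2+f_-^2dy^2,\qquad f_\pm=e^{-s}\pm\chi(s)e^{s-2T}.
\]
The curvature is $-1+O(e^{-T})$. The faces $y=\pm a$ stay totally geodesic, and they meet at a small angle along the closed geodesic $s=T$. We obtain a compact handlebody $Y_0$ with locally convex boundary of bounded area. For large $T$, the map $(x,y,s)\mapsto(x,yf_-/f_+,s)$ extends by the identity to a $2$-Lipschitz embedding of ${\rm int}\,Y_0$ in $V$.

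Extend the metric slightly beyond $Y_0$, and let $Y$ be a thin neighborhood of $Y_0$ with smooth strictly convex boundary. A short inward flow maps $Y$ into ${\rm int}\,Y_0$ with Lipschitz constant at most $2$. Composing, Theorem~\ref{minmax} gives surfaces $S_t\subset V$ of bounded area, each parallel to $\partial V$.

Let $I\subset(0,1]$ be the set of times at which $S_t$ has a disk curve of $V$ in a small set. It is open and contains all small $t$. The surface $S_1$ consists of annuli around $P$ that lie in $\{\inj<\ep\}$, and of pants that lie within $\ep$ of the totally geodesic pants. By the choice of $\ep$, a small set meets $S_1$ only in the pants, or only in annular neighborhoods of $P$. Hence $1\notin I$.

Let $t$ be the first time not in $I$. Since $V$ is $\pi_1$-injective in $N$, the Loop Theorem shows that $S_t$ is locally injective. By continuity, $S_t$ has a disk curve in the $\ep$-neighborhood of a small set. Let $P_1$ be given by Proposition~\ref{cheap}. By Lemma~\ref{pairs}(2),
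\[
v(V,P)+v(P,P_1)+v(V,P_1)=v(N-P_1)\le2v(V,P)+C.\qedhere
\]
\end{proof}

\section{The model}\label{sec:model}

\subsection{Assembling the pieces}
Let $S$ be a closed surface of genus between $2$ and $g$, let $R$ be a pants decomposition, and let $\delta\in R$. Attach a $2$-handle to $S\times[0,1]$ along $\delta\times\{0\}$. The resulting compression body carries $R$ on its outer boundary. It carries the induced decomposition on the inner boundary components that are not tori.

By Myers \cite{Mye93} it contains a knot whose exterior is irreducible, boundary irreducible, atoroidal and anannular. By Thurston's Hyperbolization Theorem this exterior, with the given decompositions, is a hyperbolic pair $J(S,R,\delta)$. There are finitely many triples $(S,R,\delta)$ up to homeomorphism. We fix one such \emph{block} for each of them.

A scheme $\sigma$ cuts $M$ into one product for each level, one compression body for each curve $\delta_V$, and solid tori. Replace the products by the pieces $Q(P,R)$, replace the compression bodies by the blocks $J(\partial V,R_V,\delta_V)$, and delete the solid tori. A curve common to the two decompositions of a level is drilled only once, and the product over a common pair of pants is collapsed.

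The pieces meet along totally geodesic thrice-punctured spheres. As in \cite{BD15,FSV19}, their metrics fit together to a complete finite volume hyperbolic manifold $\mb M_\sigma$. It is the complement of a link in $M$ with boundedly many components, and
\begin{equation}\label{lower}
\vol M<\vol\mb M_\sigma\le v(\sigma)+C.
\end{equation}

\subsection{The proof of Theorems~\ref{volume} and~\ref{model}}

\begin{pro}\label{descent}
Let $V$ be a handlebody of genus between $2$ and $g$, and let $P$ be disk-free. Then $V$ has a descent with
\[
v(P,R_V)+\sum_{V'}v(P_{V'},R_{V'})\le v(V,P)+C,
\]
where the sum is over all the smaller handlebodies of the descent.
\end{pro}

\begin{proof}
We use induction on the genus. By Lemma~\ref{generic}, Lemma~\ref{pairs}(3) and \eqref{triangle}, we may assume that $(V,P)$ is hyperbolic. Proposition~\ref{handle} gives $P_1$ and a nearby decomposition $R_V$ that contains a disk curve $\delta_V$. They satisfy
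\[
v(P,R_V)+v(V,P_1)\le v(V,P)+C.
\]
Let $V_i$ be the components of genus at least $2$ of $V$ cut along the disk. There are at most two, and there are none if $V$ has genus $2$. By Lemma~\ref{generic}, choose a disk-free decomposition $P_i'$ of $\partial V_i$ at bounded distance from $P_{V_i}$.

{\bf Claim.} We have $\sum_iv(V_i,P_i')\le v(V,P_1)+C$.

On the \emph{outside} of $(V,P_1)$, glue the product from $P_1$ to $R_V$, then the block $J(\partial V,R_V,\delta_V)$ along its outer boundary, and then the products from $P_{V_i}$ to $P_i'$. By Lemma~\ref{pairs}(2) and \eqref{triangle}, this increases $v$ by a bounded amount. Filling the drilled curves gives $V$ with a $2$-handle attached along $\delta_V$. Since $\delta_V$ already bounds a disk in $V$, this manifold is the connected sum of the components of $V$ cut along the disk, with an extra summand $S^1\times S^2$ if $\delta_V$ is non-separating. Its boundary carries the decompositions $P_i'$. The claim follows from Lemma~\ref{pairs}(1).

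Now apply the inductive hypothesis to each $(V_i,P_i')$, and use \eqref{triangle} to replace $P_i'$ by $P_{V_i}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{volume} and~\ref{model}]
Take $P$ from Proposition~\ref{closed} and apply Proposition~\ref{descent} to $(H^-,P)$ and $(H^+,P)$. Since $v(R_{H^-},R_{H^+})\le v(R_{H^-},P)+v(P,R_{H^+})$, the resulting scheme satisfies $v(\sigma)\le\vol M+C$. Together with \eqref{lower}, this proves Theorem~\ref{volume}.

It follows that every efficient scheme satisfies $\vol\mb M_\sigma-\vol M\le C$. Theorem~\ref{model} is now a case of Theorem~\ref{filling}.
\end{proof}

\part{Short curves on Heegaard splittings}

\section{Large projections give short curves}\label{sec:short}

A large non-annular projection produces a tube of large volume in the model, and such a tube cannot lie in the exceptional region. A large annular projection need not produce volume, so it requires a further estimate.

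\subsection{Two lemmas}
The first lemma is an observation of the kind used in \cite{MS13}. It holds for every splitting.

\begin{lem}\label{holes}
If some $\delta\in\D^-\cup\D^+$ has empty projection to $W$, then $d_W(\D^-,\D^+)\le C$.
\end{lem}

\begin{proof}
Say $\delta\in\D^-$. If $\delta$ separates, replace it by a non-separating disk curve on the side that does not contain $W$. The curves that bound a one-holed torus containing $\delta$ belong to $\D^-$. They fill $\Sigma-\delta$, and the mapping classes supported in $W$ permute them. So one of them cuts $W$, unless $W$ is the annulus around $\delta$. In that case the twist about $\delta$ preserves $\D^-$, and some disk curve crosses $\delta$. In both cases $\pi_W(\D^-)$ contains an orbit of the mapping class group of $W$, and such an orbit is $C$-dense.
\end{proof}

\begin{lem}\label{tube}
Let $X$ be a hyperbolic link complement in $M$ with $\vol X-\vol M$ bounded. Suppose that $X$ contains an isometric copy of $Q(P,R)$, placed along a collar of $\Sigma$. If $\gamma\notin P\cup R$ and $S_\gamma=S_\gamma(P,R)\ge C$, then $0<\ell_M(\gamma)\le C/S_\gamma$.
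\end{lem}

\begin{proof}
An isometry with complex length $\lambda=\ell+i\theta$ moves the points at distance $\rho$ from its axis by the amount $d$ given by
\begin{equation}\label{displacement}
\sinh^2(d/2)=\sinh^2(\ell/2)+|\sinh(\lambda/2)|^2\sinh^2\rho.
\end{equation}
The quotient of the $\rho$-neighborhood of the axis has volume $\pi\ell\sinh^2\rho$.

Let $\mb T\subset X$ be the tube on which $\gamma$ has displacement at most $\ep$. It is embedded, and Theorem~\ref{lbt} gives $\vol\mb T\asymp\ell/|\lambda|^2\asymp S_\gamma$. Apply Theorem~\ref{filling} with $K=2$ and $r=1$. If $S_\gamma$ is large, then $F(\mb T-\mc N_1(E))$ has volume at least $S_\gamma/C$.

By \eqref{loops}, each point of this set is the base of an essential loop of length at most $2\ep$ that is freely homotopic to $\gamma$. So $\ell_M(\gamma)>0$. By \eqref{displacement}, the set of all points of $M$ with this property has volume at most
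\[
\pi\,\ell_M(\gamma)\,\frac{\sinh^2\ep}{\sinh^2(\ell_M(\gamma)/2)}\le\frac C{\ell_M(\gamma)}.
\]
Comparing the two volumes proves the lemma.
\end{proof}

For the rest of the section, $M$ and $W$ are as in Theorem~\ref{short} and $d=d_W(\D^-,\D^+)$ is large. Fix an efficient scheme $\sigma$, and write $R^\pm=R_{H^\pm}$ and $\delta^\pm=\delta_{H^\pm}$. The decompositions $R^\pm$ have no common curve, since the Hempel distance is at least $3$. By Lemma~\ref{holes} every disk curve cuts $W$, so
\[
d_W(R^-,R^+)\ge d_W(\delta^-,\delta^+)\ge d.
\]

\subsection{The proof of Theorem~\ref{short} for non-annular subsurfaces}
If $\gamma\notin R^-\cup R^+$, then $S_\gamma(R^-,R^+)\ge d$ and Lemma~\ref{tube} applies to $\mb M_\sigma$.

Otherwise, say $\gamma\in R^-$. Let $R'$ be obtained from $R^-$ by an elementary move that replaces $\gamma$. In $\mb M_\sigma$, replace $Q(R^-,R^+)$ by $Q(R^-,R')\cup Q(R',R^+)$. This gives another hyperbolic link complement in $M$. By \eqref{triangle} its volume exceeds $\vol\mb M_\sigma$ by at most $C$. Since $d_W(R',R^+)\ge d-C$, Lemma~\ref{tube} applies again.\qed

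\subsection{The proof of Theorem~\ref{short} for annuli}
Let $W$ be the annulus around $\gamma$. By Lemma~\ref{holes}, $\gamma$ is disk-busting on both sides. So $N=M-\gamma$ is irreducible and the components of $\Sigma-\gamma$ are $\pi_1$-injective in it.

{\bf Step 1: $N$ is hyperbolic.} An incompressible torus that meets $\Sigma-\gamma$ minimally is cut into annuli. Each annulus is essential in its handlebody, or parallel to a neighborhood of $\gamma$ in $\Sigma$. Suppose that some curve of intersection is not parallel to $\gamma$. Then it bounds essential annuli on both sides, so it is disjoint from a disk on each side, and the Hempel distance is at most $2$. Hence all these curves are parallel to $\gamma$. As $\gamma$ is disk-busting, no annulus is essential, and the torus is peripheral. Since $N$ has a hyperbolic filling, it is not Seifert fibered. So it is hyperbolic by Thurston's theorem.

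Put the cusp at $\infty$ in the upper half space. Normalize so that the slope of $\Sigma-\gamma$ acts by $z\mapsto z+1$, and let the meridian act by $z\mapsto z+\omega$. By Shimizu's Lemma, the translates of the open horoball at height $1$ are disjoint. We will prove that
\begin{equation}\label{twist}
d_\gamma(\delta^-,\delta^+)\le|\omega|+C\,S_\gamma(R^-,R^+).
\end{equation}

{\bf Step 2: two coordinates for arcs.} Give $\Sigma$ a hyperbolic metric in which $\gamma$ has length $1$, and identify a lift $\tilde\gamma$ with $\mb R$. For each side $j=1,2$ of $\gamma$, let $W_j$ be the component of $\Sigma-\gamma$ on that side, and let $p_j$ be the corresponding puncture. Possibly $W_1=W_2$.

Let $a$ be an oriented essential simple arc in $W_j$ that starts at $p_j$. Let $e$ be a lift that starts on $\tilde\gamma$. Define $\tau(e)\in\mb R$ to be the initial point of its orthogeodesic representative.

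Push $\Sigma$ off $\gamma$ into $H^-$, and lift the resulting map $\Sigma\to N$ so that $\tilde\gamma$ corresponds to $\infty$. The lift of $\gamma$ at which $e$ ends then corresponds to a parabolic fixed point $z(e)$. It differs from $\infty$ because $W_j$ is $\pi_1$-injective. The deck transformation $\gamma$ adds $1$ to both $\tau(e)$ and $z(e)$. So
\[
u(a):=z(e)-\tau(e)\in\mb C
\]
does not depend on the lift.

{\bf Claim.} If $a$ and $a'$ are disjoint and start at $p_j$, then $|u(a)-u(a')|\le C$.

Extend the two arcs to an ideal triangulation of $W_j$ and realize it by a pleated surface in $N$. The horocycle of length $1$ around $p_j$ lifts to a polygonal path at some constant Euclidean height $s$. This path passes over the points $z(e)$ in their order along $\tilde\gamma$, and one period has Euclidean length $s$.

By the area bound for $W_j$, a point of the horocycle is the base of two non-commuting loops of bounded length. So it has bounded depth in the cusp of $N$, which means that $s\le C$. Choose a lift $e'$ of $a'$ between $e$ and $\gamma e$. Then $|z(e)-z(e')|\le s$ and $|\tau(e)-\tau(e')|\le1$. This proves the claim.

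Each arc starting at $p_j$ is disjoint from an essential arc with both ends at $p_j$. By Masur and Schleimer \cite[Lemma 7.2 and Theorem 13.1]{MS13}, the distance in the graph of the latter arcs is coarsely the sum of the projection distances $d_Y$, cut off at any large threshold, over the subsurfaces $Y\subset W_j$ that contain $p_j$. These subsurfaces are non-annular and have $\gamma$ in their boundary. So if $a^\pm$ is an arc of $\delta^\pm-\gamma$ starting at $p_j$, the claim gives
\begin{equation}\label{drift}
|u(a^-)-u(a^+)|\le C\,S_\gamma(R^-,R^+).
\end{equation}

{\bf Step 3: a disk has a narrow corner.} As in \cite{FSV19,FSV24}, we regard a disk as an ideal polygon. The arcs of $\delta^\pm-\gamma$ lift to a closed chain of geodesics with parabolic vertices $q_0,\dots,q_m=q_0$, where consecutive vertices are distinct.

Let $\theta_i(q,q')$ be the distance, on the horosphere at $q_i$, between the geodesics from $q_i$ to $q$ and to $q'$. Let $l\ge0$ be the distance between the horoballs at $q_i$ and $q_{i+1}$. Placing these two points at $\infty$ and $0$ shows that, for every other point $q$,
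\[
\theta_i(q,q_{i+1})\,\theta_{i+1}(q,q_i)=e^{-l}\le1.
\]
Suppose that $\theta_i(q_{i-1},q_{i+1})>2$ for all $i$. We show by induction that $q_i\ne q_0$ and $\theta_i(q_0,q_{i-1})\le1$ for $i\ge1$. This is clear for $i=1$. If it holds for $i$, then $\theta_i(q_0,q_{i+1})>1$. So $q_{i+1}\ne q_0$, and $\theta_{i+1}(q_0,q_i)\le1$. For $i=m$ we reach a contradiction. So some corner has $\theta_i(q_{i-1},q_{i+1})\le2$.

{\bf Step 4: conclusion.} At such a corner, a lift of $\delta^\pm$ crosses $\tilde\gamma$. Let $e_1^\pm,e_2^\pm$ be its two adjacent arcs, which are lifts of arcs $a_1^\pm,a_2^\pm$. Pushing $\Sigma$ into $H^+$ instead of $H^-$ moves one side relative to the other by a meridian. So, for a suitable sign of $\omega$,
\[
|z(e_2^-)-z(e_1^-)|\le2,\qquad|z(e_2^+)+\omega-z(e_1^+)|\le2.
\]
Put $t^\pm=\tau(e_2^\pm)-\tau(e_1^\pm)$. Any other lift of $\gamma$ projects to an interval of length at most $1$ in $\tilde\gamma$. Hence $t^\pm$ measures the twisting of $\delta^\pm$ about $\gamma$ up to a bounded error, and
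\[
d_\gamma(\delta^-,\delta^+)\le|t^--t^+|+C\le|\omega|+\sum_{j=1,2}|u(a_j^-)-u(a_j^+)|+C.
\]
With \eqref{drift}, this proves \eqref{twist}.

By \eqref{twist}, either $S_\gamma(R^-,R^+)\ge d/C$ or $|\omega|\ge d/2$. In the first case Lemma~\ref{tube} applies, since $\gamma$ crosses $\delta^\pm$ and so is not in $R^\pm$. In the second case the normalized length $L$ of the meridian satisfies $L^2=|\omega|^2/|{\rm Im}\,\omega|\ge d/2$. By \cite[Corollary 6.13]{FPS22}, if $L\ge7.823$ then $\gamma$ is isotopic to a geodesic of $M$ of length less than $2\pi/(L^2-28.78)$. In both cases $0<\ell_M(\gamma)\le C/d$.\qed

\section{The converse}\label{sec:converse}

\subsection{The proof of Theorem~\ref{counter}}
The examples come from surgeries on a core of $H^-$. The work lies in keeping the Hempel distance large.

Let $P$ be a pants decomposition consisting of disk curves of $H^-$. Choose it to contain the boundary $\delta_0$ of a one-holed torus $Y$, and a curve $\beta$ inside $Y$. Let $\gamma\subset Y$ meet $\beta$ once. Let $H_n^-$ be the handlebody with disk set $\D_n^-=T_\gamma^n\D^-$. This set contains $P_n=(P-\beta)\cup T_\gamma^n\beta$, and in particular it contains $\delta_0$.

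The measured laminations that cross $\gamma$, and whose intersection numbers with the boundary of each pair of pants of $P$ satisfy the strict triangle inequalities, form a nonempty open set. Let $\alpha$ be a simple closed curve in it. Since $i(\alpha,T_\gamma^n\beta)\to\infty$, the same inequalities hold for $P_n$ when $n$ is large. So in each pair of pants of $P_n$, any two boundary components are joined by an arc of $\alpha$.

By an outermost arc argument, a disk curve not in $P_n$ contains an essential arc in one of the pants with both ends on the same boundary component. Such an arc crosses $\alpha$. Thus $\alpha$ is disk-busting in $H_n^-$ for all large $n$.

The projection of a disk set to the annulus around a disk-busting curve has universally bounded diameter \cite[Theorem 1.1]{MS13}. So $\pi_\alpha(\D_n^-)$ stays at bounded distance from $\pi_\alpha(\delta_0)$. There are curves arbitrarily far from a disk set \cite{Hem01}, so we can choose $H^+$ with $d_{\mc C}(\alpha,\D^+)\ge D+2$. After twisting $H^+$ by a high power of $T_\alpha$, we may assume that $d_\alpha(\D_n^-,\D^+)>3D+3$ for all large $n$.

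Every vertex of a path of length at most $D$ from $\D_n^-$ to $\D^+$ would cross $\alpha$. Such a path would have projection of diameter at most $3D+3$, which is impossible. So $M_n=H_n^-\cup H^+$ has Hempel distance at least $D$.

Push $\gamma$ into $H^-$. Its exterior in $H^-$ is a compression body whose disk curves lie in every $\D_n^-$. So the exterior $N$ of $\gamma$ in $M_0$ has a splitting of distance at least $3$. An essential surface $S\subset N$ bounds that distance by $2-\chi(S)$ \cite{Sch06}. Hence $N$ has no essential sphere, disk, annulus or torus, and it is hyperbolic. The manifold $M_n$ is obtained by $\pm1/n$ surgery on $\gamma$ with respect to the framing by $\Sigma$, and the core of the filling is isotopic to $\gamma$. By Hyperbolic Dehn Surgery it is a geodesic for large $n$, with length tending to $0$.

Finally, fix $\delta^+\in\D^+$. If $\delta_0$ or $\delta^+$ misses $W$, then $d_W(\D_n^-,\D^+)\le C$ by Lemma~\ref{holes}. Otherwise $d_W(\D_n^-,\D^+)\le d_W(\delta_0,\delta^+)$, which is bounded in terms of $i(\delta_0,\delta^+)$, independently of $n$ and $W$.\qed

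\subsection{The proof of Theorem~\ref{converse}}
A sufficiently short geodesic of $\mb M_\sigma$ avoids the totally geodesic pants. It does not lie in a block, since there are finitely many blocks. So it lies in a piece $Q(P,R)$, where Theorem~\ref{lbt} describes it. The curves in the decompositions of $\sigma$ are bounded in number, and we count them as exceptions. It therefore suffices to match all but boundedly many short geodesics of $\mb M_\sigma$ and $M$, preserving homotopy classes and, up to a bounded factor, lengths.

For the core $c$ of a tube, let $T_c$ be the torus $\{\inj=\ep\}$ in the tube, and let $A_c(k)$ be the shell $\{\ep/k\le\inj\le k\ep\}$. The shell $A_c(8)$ lies within a universal distance $r_0$ of $T_c$ \cite{FPS19}. Let $F$ be given by Theorem~\ref{model} with $K=2$ and $r=r_0+2$.

Call a geodesic $c$ of length less than $\ep/8$, in either manifold, \emph{exceptional} if $T_c$ comes within $r_0+1$ of $E$ or $E'$. Exceptional geodesics give disjoint embedded $\ep$-balls in $\mc N_r(E)$ or $\mc N_r(E')$. So there are boundedly many of them.

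Let $c\subset\mb M_\sigma$ have length less than $\ep/8$ and not be exceptional. By \eqref{loops}, $F$ changes the injectivity radius on $A_c(8)$ by a factor of at most $2$. So $F(A_c(8))$ lies in a tube of $M$, with core $c'$. One of its boundary components lies in $\{\inj\le\ep/4\}$ and the other in $\{\inj\ge4\ep\}$. It follows that
\[
F(T_c)\subset A_{c'}(2)\subset F(A_c(8)),\qquad F^{-1}(T_{c'})\subset A_c(2).
\]
In particular $c\mapsto c'$ is injective.

The shells $A_c(2)$ and $A_{c'}(2)$ have bounded width and stay at distance at least $\ep/4$ from the cores. So their radial projections to $T_c$ and $T_{c'}$ are uniformly Lipschitz. Composing them with $F^{\pm1}$ gives uniformly Lipschitz maps between $T_c$ and $T_{c'}$ that are homotopy inverses. The meridian of $T_c$ is null-homotopic in $M$, so it is sent to the meridian of $T_{c'}$, and $c$ is homotopic to $c'$.

Thus the two tori have comparable areas and comparable meridian lengths. For a tube of radius $\rho$ with meridian $m$ we have
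\[
\ell(c)=2\pi\tanh\rho\cdot\area(T_c)/\ell(m)^2.
\]
Hence $\ell(c)\asymp\ell(c')$.

Conversely, start from a short non-exceptional $c'\subset M$. The same argument applied to $F^{-1}$ shows that $F^{-1}(A_{c'}(8))$ contains the torus $\{\inj=\ep\}$ of a tube or a cusp of $\mb M_\sigma$. Each of the boundedly many cusps occurs at most once. For every other $c'$ we get a tube, and as above its core is homotopic to $c'$ and has comparable length.\qed

\end{document}
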